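\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\title{The Maximal Ergodic Theorem in Lattice-valued $L^1$ Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\norm}[1]{\left\Vert{#1}\right\Vert}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\maketitle

\begin{abstract}
\noindent Let $\{T_t:t\geq0\}$ be a semigroup that contracts both $L^1(X)$ and $L^\infty(X)$, and let $E$ be a UMD function lattice. We prove that the lattice supremum of the ergodic averages of the semigroup maps $L^1(X,E)$ to weak $L^1$. This solves a problem of Q. Xu, which was open even for $E=\ell^q$. We also show that every positive maximal operator of weak type $(1,1)$ keeps that type on $\ell^q$-valued functions when $1<q<\infty$, and that this principle fails for some UMD lattices. Applications are given to the Fefferman--Stein inequality and to UMD-valued Riesz transforms in high dimensions.
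\end{abstract}

\section{Introduction}

This paper establishes, at the endpoint $p=1$, a common extension of the Hopf--Dunford--Schwartz maximal ergodic theorem and the vector-valued maximal theorem of C. Fefferman and E. M. Stein \cite{FS71}.

All measure spaces below are $\sigma$-finite, and $(X,\mu)$ denotes one of them.

\begin{definition}
\begin{enumerate}
\item[(a)] A linear operator $T$ on $L^1(X)$ is a \textit{Dunford--Schwartz operator} if $\norm{Tf}_q\leq\norm{f}_q$ for all $q$ in $[1,\infty]$ and all $f$ in $L^1(X)\cap L^q(X)$.
\item[(b)] A \textit{Dunford--Schwartz semigroup} is a strongly continuous semigroup $\{T_t:t\geq0\}$ of such operators on $L^1(X)$. Its \textit{ergodic averages} are
\[A_t=\frac1t\int_0^tT_s\,\dd s\qquad(t>0).\]
\end{enumerate}
\end{definition}

Neither positivity nor symmetry is required. Examples include measure-preserving flows and Markov semigroups with an invariant measure. The basic scalar result is the following.

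\begin{theorem}[Hopf--Dunford--Schwartz {\cite[Section VIII.7]{DS58}}]\label{th:HDS}
For every Dunford--Schwartz semigroup, the operator $f\mapsto\sup_{t>0}|A_tf|$ is of weak type $(1,1)$. If $f\in L^1(X)$ then $A_tf$ converges almost everywhere as $t\to\infty$.
\end{theorem}

Now let $E$ be a Banach function space over a second measure space $(\Omega,\nu)$; our conventions are set out in Section \ref{s:extensions}. For an $E$-valued function $F$ on $X$, define the \textit{lattice maximal function} by
\begin{equation}\label{eq:maximal function}
\M F(x)=\sup_{t>0}|A_tF(x)|,
\end{equation}
where the modulus and the supremum are taken pointwise on $\Omega$. When $E=\ell^q$ and $F=(f_j)$, for instance,
\[\norm{\M F(x)}_E=\Big(\sum_j\sup_{t>0}|A_tf_j(x)|^q\Big)^{1/q}.\]
The difficulty is that each coordinate chooses its own value of $t$. The smaller quantity $\sup_t\norm{A_tF(x)}_E$ is controlled by the scalar theory in every Banach space.

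Following J. Garc\'{\i}a-Cuerva, R. Mac\'{\i}as and J. L. Torrea \cite{GMT93}, one says that $E$ has the \textit{Hardy--Littlewood property} if the operator $\M$ of the translation semigroup on $\R$ is bounded on $L^p(\R,E)$ for some, or equivalently every, $p$ in $(1,\infty)$. The spaces $\ell^q$ with $1<q<\infty$ have this property \cite{FS71}, and so does every UMD function space, by work of J. Bourgain \cite{jB84} and J. L. Rubio de Francia \cite{RdF86}. General semigroups were considered by S. Charpentier and L. Deleaval \cite{CD13}, who bounded $\M$ on $L^p(X,\ell^q)$ for a restricted range of exponents. Q. Xu then settled the case $p>1$.

\begin{theorem}[Xu {\cite[Theorem 1 and Section 2]{qX15}}]\label{th:Xu}
Suppose that $E$ has the Hardy--Littlewood property and that $1<p<\infty$. There is a constant $C_{p,E}$, depending only on $p$ and $E$, such that every Dunford--Schwartz semigroup satisfies
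\[\norm{\M F}_{L^p(X,E)}\leq C_{p,E}\norm{F}_{L^p(X,E)}\qquad\forall F\in L^p(X,E).\]
\end{theorem}

Xu's proof dilates the semigroup to a group of isometries and transfers the estimate, with its constant, from the real line. This method does not reach $p=1$, since the projection in the dilation need not be bounded on weak $L^1$. Nor is the Calder\'on--Zygmund decomposition of \cite{FS71} available, because $X$ carries no geometry. In \cite[Problem 10]{qX15}, Xu asks whether $\M$ is of weak type $(1,1)$ for every UMD lattice $E$, and records that the question is open even for $\ell^q$. Our main result gives an affirmative answer.

\begin{theorem}\label{th:main}
Suppose that $\{T_t:t\geq0\}$ is a Dunford--Schwartz semigroup and that $E$ is a Banach function space with the Hardy--Littlewood property (for example, a UMD function space). If $F\in L^1(X,E)$ then
\begin{enumerate}
\item[(a)] for every positive $\alpha$,
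\[\mu\{x\in X:\norm{\M F(x)}_E>\alpha\}\leq\frac{8C_{2,E}}{\alpha}\norm{F}_{L^1(X,E)};\]
\item[(b)] for almost every $x$ in $X$ there is an element $F_\infty(x)$ of $E$ such that
\[\lim_{\delta\to0}\Big\Vert\sup_{t<\delta}|A_tF(x)-F(x)|\Big\Vert_E
=\lim_{\tau\to\infty}\Big\Vert\sup_{t>\tau}|A_tF(x)-F_\infty(x)|\Big\Vert_E=0.\]
\end{enumerate}
\end{theorem}

The hypothesis on $E$ is the weakest possible, since the weak type inequality for translations already implies the Hardy--Littlewood property \cite{GMT93}.

The proof rests on a decomposition
\begin{equation}\label{eq:decomposition}
F=G+(I-T)U,
\end{equation}
where $T$ is a positive contraction, $G$ is bounded and $U$ vanishes outside a set of controlled measure. For scalar functions, decompositions of this kind come from the filling scheme of R. Chacon and D. Ornstein \cite{CO60} (see also H. Rost \cite{hR71}) and from the work of H. Br\'ezis and W. Strauss \cite{BS73}. Y. Ouyang, D. Spector and C. Stockdale \cite{OSS26} recently used one to prove a dimension-free weak type inequality for the Riesz transforms. Spector and Stockdale \cite{SS26} observed, for the scalar heat semigroup, that the ergodic averages of the second term are nonpositive off the exceptional set. Complex-valued and Hilbert-space-valued decompositions are due to E. M. Ouhabaz \cite{eO26} and to R. Ba\~nuelos, M. Hormozi and A. Volberg \cite{BHV26}; the latter solve a nonlinear vector equation by radial truncation. We solve a nonlinear equation only for the scalar function $\norm{F}_E$, and use its solution to make $G$ and $U$ the images of $F$ under \textit{positive linear} operators. This works in every Banach space and respects the order of a lattice.

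It is natural to ask how much of Theorem \ref{th:main}(a) depends on the semigroup structure. By a \textit{positive maximal operator} we mean an operator $Mf=\sup_k|T_kf|$, where $\{T_k\}$ is any countable family of bounded positive operators on $L^1(X)$. The same formula defines $MF$ for $E$-valued $F$. Let $K(M,E)$ be the least constant $K$ in $[0,\infty]$ such that
\[\alpha\,\mu\{\norm{MF}_E>\alpha\}\leq K\norm{F}_{L^1(X,E)}\qquad\forall F\in L^1(X,E)\quad\forall\alpha>0,\]
and let $K(M)$ be the corresponding scalar constant.

\begin{theorem}\label{th:positive}
Suppose that $1<q<\infty$ and $1\leq r\leq\infty$, and put $q'=q/(q-1)$.
\begin{enumerate}
\item[(a)] Every positive maximal operator $M$ satisfies
\[K(M,L^q(\Omega))\leq4(q')^{1/q}K(M).\]
\item[(b)] If $r\geq q$ then every positive maximal operator $M$ satisfies
\[K(M,\ell^q(\ell^r))\leq8(q')^{1/q}K(M).\]
\item[(c)] If $r<q$ then there is a positive maximal operator $M$, formed from Dunford--Schwartz operators, such that $K(M)\leq2$ and $K(M,\ell^q(\ell^r))=\infty$.
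\end{enumerate}
\end{theorem}

Thus the $\ell^q$-valued weak type inequality is always a consequence of the scalar one. On the other hand, $\ell^q(\ell^r)$ is a UMD lattice when $1<r<q<\infty$, so Theorem \ref{th:main} does not follow from any such general principle.

The paper is arranged as follows. Section \ref{s:extensions} fixes conventions and collects standard facts about vector-valued extensions. The decomposition (\ref{eq:decomposition}) is constructed in Section \ref{s:filling}. Section \ref{s:maximal} uses it to prove the weak type inequality for the Ces\`aro means of a single operator, and then for semigroups. Theorem \ref{th:positive} is proved in Section \ref{s:positive}. Section \ref{s:dimension} contains two applications on $\R^n$: the constant in the weak type Fefferman--Stein inequality is $O(\sqrt n\log n)$, and the UMD-valued Riesz transforms are of weak type $(1,1)$ uniformly in $n$. The proof of Theorem \ref{th:main} is completed in Section \ref{s:proof}.

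\section{Lattice-valued extensions of contractions}\label{s:extensions}

A \textit{Banach function space} over $(\Omega,\nu)$ is a Banach space $E$ of classes of measurable functions with two properties.
\begin{enumerate}
\item[(a)] If $\eta$ is measurable, $\xi\in E$ and $|\eta|\leq|\xi|$, then $\eta\in E$ and $\norm{\eta}_E\leq\norm{\xi}_E$.
\item[(b)] If $0\leq\xi_n\uparrow\xi$ almost everywhere then $\norm{\xi_n}_E\uparrow\norm{\xi}_E$, where $\norm{\xi}_E=\infty$ when $\xi\notin E$.
\end{enumerate}
The second is the \textit{Fatou property}. It is automatic for reflexive spaces, and in particular for UMD spaces.

If $\B$ is a Banach space and $F\in L^p(X,\B)$ then $\norm{F}_p$ is the Bochner norm of $F$, while $\norm{F}_\B$ is the scalar function $x\mapsto\norm{F(x)}_\B$. If $\B=E$ then $|F|$ is the $E$-valued function $x\mapsto|F(x)|$. A \textit{simple function} is a finite sum $\sum_l1_{X_l}\xi_l$, where $\xi_l\in\B$ and the sets $X_l$ are disjoint and of finite measure.

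\begin{lemma}\label{lem:extension}
Suppose that $T$ is a bounded operator on $L^1(X)$. Then the formula $T(\sum_l1_{X_l}\xi_l)=\sum_l(T1_{X_l})\xi_l$ determines an operator on $L^1(X,\B)$ of norm at most $\norm{T}$. If $S$ is a bounded positive operator such that $|Tf|\leq S|f|$ for all $f$ in $L^1(X)$, then
\[\norm{TF}_\B\leq S\norm{F}_\B\quad\forall F\in L^1(X,\B)\qquad\text{and}\qquad|TF|\leq S|F|\quad\forall F\in L^1(X,E).\]
\end{lemma}

\begin{proof}
For simple functions each assertion is an instance of the triangle inequality. The general case follows by density.
\end{proof}

In particular, the extension of a positive operator preserves the order of $L^1(X,E)$. Every Dunford--Schwartz operator $T$ has a \textit{linear modulus}, which is a positive Dunford--Schwartz operator $S$ satisfying $|Tf|\leq S|f|$; see \cite[Lemma VIII.6.4]{DS58}.

By density of the simple functions, a Dunford--Schwartz semigroup is strongly continuous on $L^1(X,E)$. Hence $t\mapsto A_tF$ is continuous in $L^1(X,E)$. As usual, we take suprema over $t$ along the positive rationals in order to avoid choosing representatives. Continuity shows that the resulting function $\M F$ dominates $|A_tF|$ almost everywhere for each real $t>0$. The function $\norm{\M F}_E$ is measurable by the Fatou property.

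In \cite{qX15} strong continuity is assumed on $L^2(X)$ rather than on $L^1(X)$. Our definition covers that situation. Indeed, if $f\in L^1(X)\cap L^2(X)$ and $t_n\to0$, then $T_{t_n}f\to f$ almost everywhere along a subsequence. Since $\norm{T_{t_n}f}_1\leq\norm{f}_1$, the lemmas of Fatou and Riesz--Scheff\'e give convergence in $L^1(X)$ along that subsequence, and strong continuity on $L^1(X)$ follows.

\section{A linear filling scheme}\label{s:filling}

In this section $T$ is a positive operator on $L^1(X)$ with $\norm{T}<1$, and $\lambda$ is a positive number. We prove the following substitute for the Calder\'on--Zygmund decomposition.

\begin{theorem}\label{th:filling}
Suppose that $\B$ is a Banach space and that $F\in L^1(X,\B)$. Then there are functions $G$ and $U$ in $L^1(X,\B)$ and a measurable subset $D$ of $X$ such that
\begin{enumerate}
\item[(a)] $F=G+(I-T)U$;
\item[(b)] $\norm{G}_\infty\leq\lambda$ and $\norm{G}_1\leq\norm{F}_1$, so that $\norm{G}_2^2\leq\lambda\norm{F}_1$;
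\item[(c)] $U=0$ off $D$, and $\mu(D)\leq\norm{F}_1/\lambda$; and
\item[(d)] if $\B$ is a Banach function space and $F\geq0$ then $G\geq0$ and $U\geq0$.
\end{enumerate}
\end{theorem}

We start with the scalar filling scheme, written as a fixed point equation.

\begin{lemma}\label{lem:scalar filling}
Suppose that $f\in L^1(X)$ and $f\geq0$. Then there are nonnegative functions $u$ and $g$ in $L^1(X)$ and a measurable function $a:X\to[0,1]$ such that
\begin{equation}\label{eq:scalar filling}
u=a(f+Tu),\qquad g=(1-a)(f+Tu),
\end{equation}
and such that $g\leq\lambda$, $\norm{g}_1\leq\norm{f}_1$ and $\mu\{u>0\}\leq\norm{f}_1/\lambda$.
\end{lemma}

\begin{proof}
The map $u\mapsto(f+Tu-\lambda)^+$ sends the positive cone of $L^1(X)$ into itself and has Lipschitz constant at most $\norm{T}$. It therefore has a fixed point $u$. Put $g=\min(f+Tu,\lambda)$, so that
\[u+g=f+Tu.\]
Integrating this identity gives $\norm{g}_1=\norm{f}_1+\norm{Tu}_1-\norm{u}_1\leq\norm{f}_1$. Moreover $g=\lambda$ wherever $u>0$, whence $\lambda\mu\{u>0\}\leq\norm{f}_1$. Finally, let $a=u/(u+g)$ where $u>0$ and $a=0$ elsewhere. Then (\ref{eq:scalar filling}) holds.
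\end{proof}

One may think of $a(x)$ as the proportion of the mass arriving at $x$ that is sent on by $T$. Once $a$ is fixed, the equations (\ref{eq:scalar filling}) are linear and can be solved for other data.

\begin{proof}[Proof of Theorem \ref{th:filling}]
Apply Lemma \ref{lem:scalar filling} with $f=\norm{F}_\B$ and let $D=\{u>0\}$. Write $aT$ for the operator $T$ followed by multiplication by $a$. Its norm on $L^1(X,\B)$ is less than $1$, so we may define
\[U=\sum_{k=0}^\infty(aT)^k(aF),\qquad G=(1-a)(F+TU).\]
Then $U=a(F+TU)$. Hence $U+G=F+TU$, which is (a).

The first equation of (\ref{eq:scalar filling}) shows that $u=\sum_{k\geq0}(aT)^k(af)$. Applying Lemma \ref{lem:extension} to each term of the series for $U$, we obtain $\norm{U}_\B\leq u$. Consequently
\[\norm{G}_\B\leq(1-a)(f+Tu)=g.\]
Statements (b) and (c) now follow from Lemma \ref{lem:scalar filling}. Statement (d) holds because $T$ and the multiplications by $a$ and $1-a$ are positive operators.
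\end{proof}

\section{The weak type maximal theorem}\label{s:maximal}

Throughout this section $E$ has the Hardy--Littlewood property. For a Dunford--Schwartz operator $T$, put
\[\M_TF=\sup_{n\geq1}\Big|\frac1n\sum_{k=0}^{n-1}T^kF\Big|\qquad\forall F\in L^1(X,E).\]

\begin{theorem}\label{th:discrete}
If $T$ is a Dunford--Schwartz operator then
\begin{equation}\label{eq:discrete}
\mu\{\norm{\M_TF}_E>\alpha\}\leq\frac{8C_{2,E}}{\alpha}\norm{F}_1\qquad\forall F\in L^1(X,E)\quad\forall\alpha>0.
\end{equation}
\end{theorem}

The bounded part of the decomposition will be estimated by a discrete form of Theorem \ref{th:Xu}, obtained from a standard comparison of averages.

\begin{lemma}\label{lem:L2}
Suppose that $S$ is a positive Dunford--Schwartz operator and that $G$ is a nonnegative function in $L^1(X,E)\cap L^2(X,E)$. Then $\norm{\M_SG}_2\leq4C_{2,E}\norm{G}_2$.
\end{lemma}

\begin{proof}
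The operators $e^{t(S-I)}=e^{-t}\sum_kt^kS^k/k!$ form a Dunford--Schwartz semigroup. Let $A_t$ denote its averages. The probability density $e^{-t}t^k/k!$ on $(0,\infty)$ has mean $k+1$, so it gives mass at least $1/2$ to $(0,2n)$ when $k<n$, by Markov's inequality. Therefore
\[A_{2n}G=\frac1{2n}\sum_{k=0}^\infty\Big(\int_0^{2n}e^{-t}\frac{t^k}{k!}\,\dd t\Big)S^kG\geq\frac1{4n}\sum_{k=0}^{n-1}S^kG.\]
Thus $\M_SG\leq4\M G$, and Theorem \ref{th:Xu} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:discrete}]
By Lemma \ref{lem:extension}, replacing $T$ by its linear modulus and $F$ by $|F|$ can only increase $\M_TF$. So assume that $T$ is positive and that $F\geq0$. Then $\M_{\rho T}F$ increases to $\M_TF$ as $\rho$ increases to $1$. By the Fatou property it is enough to prove (\ref{eq:discrete}) for $S=\rho T$, where $0<\rho<1$.

Fix $\lambda>0$, and let $G$, $U$ and $D$ be given by Theorem \ref{th:filling} for the operator $S$. For every $n$,
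\[\sum_{k=0}^{n-1}S^kF=\sum_{k=0}^{n-1}S^kG+U-S^nU.\]
Now $S^nU\geq0$, and $U=0$ off $D$. It follows that, in the order of $E$,
\[0\leq\sum_{k=0}^{n-1}S^kF(x)\leq\sum_{k=0}^{n-1}S^kG(x)\]
for every $n$ and almost every $x$ outside $D$. Hence
\[\M_SF\leq\M_SG\qquad\text{almost everywhere on }X\setminus D.\]
Chebyshev's inequality, Lemma \ref{lem:L2} and Theorem \ref{th:filling} now give
\[\mu\{\norm{\M_SF}_E>\alpha\}\leq\mu(D)+\frac{\norm{\M_SG}_2^2}{\alpha^2}
\leq\Big(\frac1\lambda+\frac{16C_{2,E}^2\lambda}{\alpha^2}\Big)\norm{F}_1.\]
The choice $\lambda=\alpha/(4C_{2,E})$ yields (\ref{eq:discrete}).
\end{proof}

\begin{corollary}\label{cor:continuous}
For every Dunford--Schwartz semigroup, inequality (\ref{eq:discrete}) holds with $\M$ in place of $\M_T$.
\end{corollary}

\begin{proof}
If $\delta>0$ then the semigroup law gives
\[A_{n\delta}F=\frac1n\sum_{k=0}^{n-1}T_\delta^k(A_\delta F).\]
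Thus $\sup_n|A_{n\delta}F|=\M_{T_\delta}(A_\delta F)$. Since $\norm{A_\delta F}_1\leq\norm{F}_1$, Theorem \ref{th:discrete} shows that
\[\mu\Big\{\Big\Vert\sup_{n\geq1}|A_{n\delta}F|\Big\Vert_E>\alpha\Big\}\leq\frac{8C_{2,E}}{\alpha}\norm{F}_1.\]
Take $\delta=1/m!$ and let $m\to\infty$. The sets $\{n\delta:n\geq1\}$ increase to the positive rationals, and the Fatou property finishes the proof.
\end{proof}

\section{Positive maximal operators}\label{s:positive}

This section contains the proof of Theorem \ref{th:positive}, which is independent of the two preceding sections. Let $M=\sup_k|T_k(\cdot)|$ be a positive maximal operator. To estimate $K(M,E)$ it suffices to consider simple functions. Indeed, each map $F\mapsto\max_{k\leq N}|T_kF|$ is continuous on $L^1(X,E)$, and the Fatou property allows $N$ to tend to infinity. For simple $F$, write $F_\omega(x)=F(x)(\omega)$. Then $(x,\omega)\mapsto MF_\omega(x)$ is a jointly measurable representative of $MF$.

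For part (a) we use the interpolation argument of Marcinkiewicz, with one change: each coordinate is truncated at a multiple of the \textit{function} $\norm{F}_E$, rather than at a constant height.

\begin{proof}[Proof of Theorem \ref{th:positive}(a)]
Write $E=L^q(\Omega)$ and $K=K(M)$, and assume that $K$ is finite. Take a simple function $F$ and a positive number $\lambda$, and put
\[f=\norm{F}_E,\qquad Y=\{Mf\leq\lambda\}.\]
We may assume that every $F_\omega$ vanishes where $f$ does, and we restrict the integrals involving $1/f$ to $\{f>0\}$. For $\omega$ in $\Omega$ and $s>0$, let
\[h_{\omega,s}=|F_\omega|\,1_{\{|F_\omega|>sf/(2\lambda)\}}.\]
Then $|F_\omega|\leq sf/(2\lambda)+h_{\omega,s}$. Since the operators $T_k$ are positive, it follows that $MF_\omega\leq s/2+Mh_{\omega,s}$ on $Y$. Hence
\[\mu(Y\cap\{MF_\omega>s\})\leq\frac{2K}{s}\int_Xh_{\omega,s}\,\dd\mu.\]
Multiplying by $qs^{q-1}$ and integrating in $s$, we find that
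\begin{align*}
\int_Y(MF_\omega)^q\,\dd\mu
&\leq2Kq\int_X|F_\omega|\int_0^{2\lambda|F_\omega|/f}s^{q-2}\,\dd s\,\dd\mu\\
&=2^qq'K\lambda^{q-1}\int_X|F_\omega|^qf^{1-q}\,\dd\mu.
\end{align*}
Now integrate in $\omega$. As $\int_\Omega|F_\omega|^q\,\dd\nu(\omega)=f^q$, the result is
\[\int_Y\norm{MF}_E^q\,\dd\mu\leq2^qq'K\lambda^{q-1}\norm{f}_1.\]
Also $\mu(X\setminus Y)\leq K\norm{f}_1/\lambda$. Therefore
\[\mu\{\norm{MF}_E>\alpha\}\leq\frac{K\norm{f}_1}{\lambda}\Big(1+\frac{2^qq'\lambda^q}{\alpha^q}\Big),\]
and it remains to take $\lambda=\alpha/(2(q')^{1/q})$.
\end{proof}

The order of the constant as $q\to1$ cannot be improved. For the translation semigroup on $\R$, take $F=(1_{[j,j+1)})_{j=1}^{2N}$. Then $\norm{F}_1=2N$, while $\norm{\M F}_{\ell^q}\geq(\sum_{k=2}^{N+1}k^{-q})^{1/q}$ on $[0,N)$.

Part (b) is obtained by interpolation. Suppose that $E_0$ and $E_1$ are Banach function spaces over $\Omega$ and that $0<\theta<1$. The \textit{Calder\'on product} $E_0^{1-\theta}E_1^\theta$ (see \cite{aC64}) is the function space with norm
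\[\norm{\xi}=\inf\big\{\norm{\eta}_{E_0}^{1-\theta}\norm{\zeta}_{E_1}^\theta:\eta,\zeta\geq0,\ |\xi|\leq\eta^{1-\theta}\zeta^\theta\big\}.\]

\begin{lemma}\label{lem:product}
If $E=E_0^{1-\theta}E_1^\theta$ then $K(M,E)\leq2K(M,E_0)^{1-\theta}K(M,E_1)^\theta$.
\end{lemma}

\begin{proof}
Write $K_i=K(M,E_i)$. We may assume that both constants are positive and finite. Let $F=\sum_l1_{X_l}\xi_l$ be simple and let $\epsilon>0$. After rescaling a nearly optimal factorisation, we can find nonnegative $\eta_l$ and $\zeta_l$ such that $|\xi_l|\leq\eta_l^{1-\theta}\zeta_l^\theta$ and such that $\norm{\eta_l}_{E_0}$ and $\norm{\zeta_l}_{E_1}$ are both at most $(1+\epsilon)\norm{\xi_l}_E$. Put $F_0=\sum_l1_{X_l}\eta_l$ and $F_1=\sum_l1_{X_l}\zeta_l$. Since $T_k1_{X_l}\geq0$, H\"older's inequality for finite sums gives $MF\leq(MF_0)^{1-\theta}(MF_1)^\theta$. So for every $s>0$,
\[\{\norm{MF}_E>sK_0^{1-\theta}K_1^\theta\}\subseteq\{\norm{MF_0}_{E_0}>sK_0\}\cup\{\norm{MF_1}_{E_1}>sK_1\}.\]
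The set on the right has measure at most $2(1+\epsilon)\norm{F}_1/s$.
\end{proof}

In what follows, the norm of $\xi=(\xi_{ij})$ in $\ell^q(\ell^r)$ is the $\ell^q$ norm of the sequence $b_i=\norm{(\xi_{ij})_j}_{\ell^r}$.

\begin{proof}[Proof of Theorem \ref{th:positive}(b)]
Part (a) gives the constant $4(q')^{1/q}K(M)$ for $\ell^q(\ell^q)$. It gives the same constant for $\ell^q(\ell^\infty)$, because $\sup_jMF_{ij}\leq M(\sup_j|F_{ij}|)$. If $q<r<\infty$ and $\theta=q/r$ then
\[\ell^q(\ell^r)=\ell^q(\ell^\infty)^{1-\theta}\,\ell^q(\ell^q)^\theta\]
with equal norms. One inequality between the norms is H\"older's, and the other follows by taking $\eta_{ij}=b_i$ and $\zeta_{ij}=b_i(|\xi_{ij}|/b_i)^{r/q}$, with $\zeta_{ij}=0$ if $b_i=0$. Now apply Lemma \ref{lem:product}.
\end{proof}

The example for part (c) comes from a martingale whose last variable is resampled. Its scalar bound is an instance of the comparison of maxima of tangent sequences (see P. Hitczenko \cite{pH88}); we include the short argument.

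\begin{proof}[Proof of Theorem \ref{th:positive}(c)]
Fix a positive integer $N$, let $Z=\{1,\ldots,N^3\}$, and give $X_N=Z^{N+1}$ the uniform probability measure $\mu$. Write its points as $x=(x_0,x_1,\ldots,x_N)$. For a function $f$ on $X_N$, let $f_j(x_1,\ldots,x_j)$ be its conditional expectation given $x_1,\ldots,x_j$, and define
\[T_jf(x)=f_j(x_1,\ldots,x_{j-1},x_0)\qquad(1\leq j\leq N).\]
Each $T_j$ is positive and preserves constants and integrals, so it is a Dunford--Schwartz operator. Put $M_Nf=\max_j|T_jf|$.

We first show that $K(M_N)\leq2$. Take $f\geq0$ and $\alpha>0$. Let $p_j(x_1,\ldots,x_{j-1})$ be the proportion of $z$ in $Z$ for which $f_j(x_1,\ldots,x_{j-1},z)>\alpha$. Let $\sigma$ be the first $j$ such that $f_j(x_1,\ldots,x_j)>\alpha$, with $\sigma=\infty$ if there is none. A union bound in the variable $x_0$ gives
\[\mu\{M_Nf>\alpha\}\leq\int\min\Big(1,\sum_{j=1}^Np_j\Big)\dd\mu
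\leq\mu\{\sigma<\infty\}+\sum_{j=1}^N\int_{\{\sigma\geq j\}}p_j\,\dd\mu.\]
The event $\{\sigma\geq j\}$ depends only on $x_1,\ldots,x_{j-1}$, so the $j$th integral on the right equals $\mu\{\sigma=j\}$. Hence the right-hand side is $2\mu\{\sigma<\infty\}$, which is at most $2\norm{f}_1/\alpha$ by Doob's inequality.

Next, let $E=\ell^q(\ell^r)$ and define $F_{ij}(x)=1_{\{x_j=i\}}$ for $i$ in $Z$ and $1\leq j\leq N$, all other coordinates being zero. We have $\norm{F(x)}_E\leq N$ always, and $\norm{F(x)}_E=N^{1/q}$ when $x_1,\ldots,x_N$ are distinct. They fail to be distinct with probability at most $1/N$. Thus $\norm{F}_1\leq N^{1/q}+1$. On the other hand, $T_jF_{ij}(x)=1_{\{x_0=i\}}$. So the row $i=x_0$ of $M_NF(x)$ has $N$ entries of size at least $1$, and $\norm{M_NF}_E\geq N^{1/r}$ everywhere. It follows that
\[K(M_N,E)\geq\frac{N^{1/r}}{N^{1/q}+1},\]
which is unbounded in $N$ because $r<q$. Finally, let $X$ be the disjoint union of the spaces $X_N$, and let $T_j$ act on each of them separately, as zero when $j>N$. The resulting maximal operator has the required properties.
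\end{proof}

\section{Estimates in high dimensions}\label{s:dimension}

Let $M_n$ now denote the centred Hardy--Littlewood maximal operator over Euclidean balls in $\R^n$. The constants produced by the method of \cite{FS71} grow exponentially with $n$. For $p>1$, Deleaval and C. Kriegler \cite{DK19} replaced them by constants independent of $n$. We know of no earlier subexponential bound for the vector-valued inequality at $p=1$.

We shall use two scalar results, in which $C$ is an absolute constant. The first, due to Spector and Stockdale \cite[Theorem 1.1]{SS26}, is that
\begin{equation}\label{eq:SS}
K(M_n)\leq C\sqrt n\log(1+n).
\end{equation}
The second, due to Stein and J.-O. Str\"omberg \cite{StSt83}, is that
\begin{equation}\label{eq:StSt}
M_nf\leq Cn\sup_{t>0}\frac1t\int_0^te^{s\Delta}|f|\,\dd s.
\end{equation}

\begin{corollary}\label{cor:dimension}
\begin{enumerate}
\item[(a)] If $1<q<\infty$ then $K(M_n,L^q(\Omega))\leq4C(q')^{1/q}\sqrt n\log(1+n)$.
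\item[(b)] If $E$ has the Hardy--Littlewood property then $K(M_n,E)\leq8CC_{2,E}\,n$.
\item[(c)] If $E$ is a UMD function space then $K(M_n,E)=O(n^{1-\epsilon})$ for some positive $\epsilon$ depending on $E$.
\end{enumerate}
\end{corollary}

\begin{proof}
Rational radii suffice to define $M_n$, so it is a positive maximal operator. Part (a) follows from Theorem \ref{th:positive}(a) and (\ref{eq:SS}). For (b), apply (\ref{eq:StSt}) to each coordinate of a simple function and use Corollary \ref{cor:continuous} for the heat semigroup.

By a theorem of Rubio de Francia \cite{RdF86}, a UMD function space is, up to an equivalent norm, a complex interpolation space $(L^2(\Omega),E_1)_{[\theta]}$, where $E_1$ is a UMD function space and $0<\theta<1$. For reflexive function spaces this interpolation space is the Calder\'on product \cite{aC64}. Lemma \ref{lem:product} and parts (a) and (b) therefore give (c) for every $\epsilon<(1-\theta)/2$.
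\end{proof}

Our second application uses Theorem \ref{th:filling} in spaces with no lattice structure. Let $L=(-\Delta)^{1/2}$, and let $R=\nabla L^{-1}=(R_1,\ldots,R_n)$ be the vector of Riesz transforms. Equip $\B^n$ with the norm
\[\norm{(\xi_1,\ldots,\xi_n)}_\gamma=\Big(\EE\Big\Vert\sum_{j=1}^n\gamma_j\xi_j\Big\Vert_\B^2\Big)^{1/2},\]
where $\gamma=(\gamma_1,\ldots,\gamma_n)$ is a standard Gaussian vector. The next result extends the scalar theorem of \cite{OSS26}. As there, the locality of the gradient removes the bad part.

\begin{theorem}\label{th:Riesz}
If $\B$ is a UMD space then there is a constant $C_\B$, independent of $n$, such that
\[\big|\{\norm{RF}_\gamma>\alpha\}\big|\leq\frac{C_\B}{\alpha}\norm{F}_1\qquad\forall F\in L^1(\R^n,\B)\cap L^2(\R^n,\B)\quad\forall\alpha>0.\]
\end{theorem}

\begin{proof}
We first recall G. Pisier's proof \cite{gP88} of the $L^2$ bound. Let $H_y$ be the Hilbert transform in the direction $y$, with multiplier $i\,\mathrm{sgn}\langle y,\cdot\rangle$. Its norm on $L^2(\R^n,\B)$ is at most that of the Hilbert transform on $L^2(\R,\B)$. A comparison of multipliers shows that $R_j=\sqrt{\pi/2}\,\EE(\gamma_jH_\gamma)$. The Gaussian projection $\phi\mapsto\sum_j\gamma_j\EE(\gamma_j\phi)$ is bounded on $\B$-valued $L^2$ uniformly in $n$, because UMD spaces are $K$-convex (see \cite[Section 7.4]{HNVW17}). Hence
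\[\norm{RF}_{L^2(\R^n,\B^n)}\leq\kappa\norm{F}_2,\]
where the positive constant $\kappa$ depends only on $\B$.

By this bound and density, we may assume that $F$ is simple. We may then replace $\B$ by the finite-dimensional span of the values of $F$. Fix $\lambda>0$ and $\epsilon>0$. For $h>0$, the operator $Q_h=(I+hL)^{-1}$ is an average of the Poisson semigroup, so it is convolution with a probability measure. Apply Theorem \ref{th:filling} with $T=(1+\epsilon h)^{-1}Q_h$ to obtain $G_h$ and $U_h$. With $V_h=h(1+\epsilon h)^{-1}U_h$, the conclusions become
\[F=G_h+(\epsilon+LQ_h)V_h,\qquad\norm{G_h}_2^2\leq\lambda\norm{F}_1,\qquad|\{V_h\neq0\}|\leq\norm{F}_1/\lambda.\]

Along a sequence $h\to0$, the functions $G_h$ converge weakly in $L^2$ to a function $G$ with $\norm{G}_2^2\leq\lambda\norm{F}_1$. The multipliers of $(\epsilon+LQ_h)^{-1}$ and $(\epsilon+L)^{-1}$ differ by at most $h$, and $(\epsilon+L)^{-1}$ maps $L^2$ boundedly into the Sobolev space $W^{1,2}$. By Rellich's theorem, $V_h$ therefore converges locally in $L^2$ to
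\[V=(\epsilon+L)^{-1}(F-G)\in W^{1,2}(\R^n,\B).\]
Passing to an almost everywhere convergent subsequence and using Fatou's lemma, we see that $|\{V\neq0\}|\leq\norm{F}_1/\lambda$.

Put $R^\epsilon=\nabla(\epsilon+L)^{-1}=R(I-Q_{1/\epsilon})$. Its $L^2$ norm is at most $2\kappa$. We have $R^\epsilon F=R^\epsilon G+\nabla V$, and $\nabla V=0$ almost everywhere on $\{V=0\}$. Hence
\[\big|\{\norm{R^\epsilon F}_\gamma>\alpha\}\big|\leq\Big(\frac1\lambda+\frac{4\kappa^2\lambda}{\alpha^2}\Big)\norm{F}_1,\]
and the right-hand side equals $4\kappa\norm{F}_1/\alpha$ when $\lambda=\alpha/(2\kappa)$. By Plancherel's theorem, $R^\epsilon F\to RF$ in $L^2$ as $\epsilon\to0$. The result follows with $C_\B=4\kappa$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{s:proof}

Part (a) is Corollary \ref{cor:continuous}. To prove (b), define for $F$ in $L^1(X,E)$ the oscillations
\[O_0F=\lim_{\delta\to0}\Big\Vert\sup_{t<\delta}|A_tF-F|\Big\Vert_E,\qquad
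O_\infty F=\lim_{\tau\to\infty}\Big\Vert\sup_{s,t>\tau}|A_tF-A_sF|\Big\Vert_E,\]
and let $OF=O_0F+O_\infty F$. The operator $O$ is subadditive, and
\begin{equation}\label{eq:oscillation}
OF\leq3\norm{\M F}_E+\norm{F}_E.
\end{equation}

Suppose that $f=A_\epsilon h$, where $\epsilon>0$ and $h\in L^1(X)\cap L^\infty(X)$. Then
\[T_sf-f=\frac1\epsilon\Big(\int_\epsilon^{\epsilon+s}T_rh\,\dd r-\int_0^sT_rh\,\dd r\Big),\]
so $\norm{A_tf-f}_\infty\leq t\norm{h}_\infty/\epsilon$. Also $A_tf$ converges almost everywhere as $t\to\infty$, by Theorem \ref{th:HDS}. Hence $OH=0$ almost everywhere whenever $H$ is a finite sum of functions $f\xi$, with $f$ of this form and $\xi$ in $E$. By strong continuity, such sums are dense in $L^1(X,E)$.

For any such $H$ we have $OF\leq O(F-H)$. Inequality (\ref{eq:oscillation}) and part (a) give
\[\mu\{OF>4\alpha\}\leq\frac{8C_{2,E}+1}{\alpha}\norm{F-H}_1\qquad\forall\alpha>0.\]
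The right-hand side can be made arbitrarily small, so $OF=0$ almost everywhere. This proves the assertion at $t=0$. It also shows that, for almost every $x$, the averages $A_tF(x)$ converge in $E$ as $t\to\infty$ to some element $F_\infty(x)$. Since order intervals in $E$ are closed,
\[\sup_{t>\tau}|A_tF(x)-F_\infty(x)|\leq\sup_{s,t>\tau}|A_tF(x)-A_sF(x)|\]
for all large $\tau$. The norm of the right-hand side tends to $O_\infty F(x)=0$, and the proof is complete. \qed

\end{document}
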